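\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{mainthm}[dfn]{Main Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}

\def\proof{\par\medskip\noindent{\it Proof: }}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\PP{{\mathbb P}}
\def\O{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\g{{\mathfrak g}}
\def\a{{\mathfrak a}}
\def\al{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\De{\Delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\eps{\varepsilon}
\def\ul{\underline}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
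\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Folded paths and bundles over the projective line with applications
to saturation for the exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we lower the saturation factors for the structure constants of
the spherical Hecke rings and the representation rings of the exceptional
groups. For the root systems $F_4,E_6,E_7,E_8$ we obtain the factors
$2,2,6,12$ for both rings. The factors known before were $12,6,12,60$ for the
Hecke rings and $144,36,144,3600$ for the representation rings. For the
representation ring of $F_4$ the factor $2$ is the least possible. It follows
that $12$ is a saturation factor for every split reductive group.
\end{abstract}

\section{Introduction}

In this paper we study the two algebra problems listed below. Kapovich, Leeb
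and Millson \cite{KLM} related them to triangles in spaces of nonpositive
curvature, and we keep their labels.

Let $\ul{G}$ be a split reductive group over $\Q$ with root system $R$ of rank
$\ell$, and let $G^\vee$ be its complex Langlands dual. Let $\K$ be a
nonarchimedean local field with valuation ring $\O$. A dominant cocharacter
$\la$ of $\ul{G}$ labels both a $\ul{G}(\O)$-double coset in $\ul{G}(\K)$ and
an irreducible representation $V_\la$ of $G^\vee$.

\begin{itemize}
\item {\bf Q3. Products of double cosets.} For which triples
$\tau=(\tau_1,\tau_2,\tau_3)$ does the product of the three double cosets
contain $1$?
\item {\bf Q4. Tensor invariants.} For which triples $\tau$ is
$(V_{\tau_1}\otimes V_{\tau_2}\otimes V_{\tau_3})^{G^\vee}\ne 0$?
\end{itemize}

We write $Sol({\bf Q3})$ and $Sol({\bf Q4})$ for the solution sets. Let $\De$
be the Weyl chamber and let $D\subset\De^3$ be the cone defined by the
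generalized triangle inequalities. It is the common solution set of the
eigenvalue problem {\bf Q1} and the singular value problem {\bf Q2} of
\cite{KLM}. Let $\La$ be the lattice of triples of cocharacters whose sum lies
in the coroot lattice $Q(R^\vee)$. For irreducible $R$ let $m_1,\dots,m_\ell$
be the coefficients of the highest root and let $k_R$ be their least common
multiple. The Main Theorem of \cite{KLM} gives
\begin{equation}\label{klm}
Sol({\bf Q4})\subset Sol({\bf Q3})\subset D\cap\La,\qquad
k_R\cdot(D\cap\La)\subset Sol({\bf Q3}).
\end{equation}
A natural number $k$ is a {\em saturation factor} for one of the problems if
its solution set contains $k\cdot(D\cap\La)$. By (\ref{klm}), a saturation
factor for {\bf Q4} is also one for {\bf Q3}. Kapovich and Millson \cite{KM2}
proved that $k_R^2$ is a saturation factor for {\bf Q4}.

\medskip
Our main result is the following.

\begin{mainthm}\label{main}
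Suppose that $R$ is irreducible and $\tau\in D\cap\La$.

1. There is $m\in\{1,m_1,\dots,m_\ell\}$ such that $m\tau\in Sol({\bf Q4})$.
In particular $m\le 6$, and $k_R$ is a saturation factor for {\bf Q4}.

2. If $R$ is $F_4$ or $E_6$, then $2\tau\in Sol({\bf Q4})$.

3. If $R$ is $E_7$, then $2\tau$ or $3\tau$, and hence $6\tau$, belongs to
$Sol({\bf Q4})$.

4. If $R$ is $E_8$, then $12\tau\in Sol({\bf Q4})$.
\end{mainthm}

The next table compares these factors with the best earlier ones known to us
(see also the survey \cite{Ku}).
$$
\begin{array}{|l|c|c|c|c|}
\hline
 & F_4 & E_6 & E_7 & E_8\\ \hline
\hbox{Problem {\bf Q3}, \cite{KLM}} & 12 & 6 & 12 & 60\\ \hline
\hbox{Problem {\bf Q4}, \cite{KM2}} & 144 & 36 & 144 & 3600\\ \hline
\hbox{Both problems, Theorem \ref{main}} & 2 & 2 & 6 & 12\\ \hline
\end{array}
$$

\begin{rem}
For the other root systems the least saturation factor for {\bf Q4} was already
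known. It is $1$ in type $A$, by Knutson and Tao \cite{KT}. It is $1$ in type
$D$ by the recent preprint \cite{OAI}, the ranks $4,5,6$ being due to
\cite{KKM, Ki}. It is $2$ in types $B$ and $C$ by \cite{BK, Sa, HS}, and $2$
for $G_2$ by \cite{KLM, KM1}.
\end{rem}

Both problems split over the irreducible components of $R$. Hence Theorem
\ref{main} and the result for $G_2$ give:

\begin{cor}
For every split reductive group, $12$ is a saturation factor for {\bf Q3} and
{\bf Q4}. If $R$ has no component of type $E_7$ or $E_8$, then so is $2$.
\end{cor}

\begin{rem}
The root system $F_4$ was the last non-simply-laced one for which the expected
factor $2$ was not established. Hong and Shen \cite{HS} derived it from the
conjectural factor $1$ for $E_6$. For {\bf Q4} it cannot be lowered. Indeed,
let $\theta$ and $\varpi$ be the highest weights of the $52$- and
$26$-dimensional representations. The irreducible summands of
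$V_\theta\otimes V_\theta$ have dimensions $1,52,324,1053,1274$, the third one
being $V_{2\varpi}$. So $(\theta,\theta,\varpi)$ lies in the convex cone $D$,
but not in $Sol({\bf Q4})$.
\end{rem}

\begin{rem}
Kapovich and Millson \cite{KM1} conjectured that $1$ is a saturation factor for
all simply-laced root systems. We do not prove this for $E_6$, $E_7$ or $E_8$.
\end{rem}

The proof has two steps. In the first we maximize the area under a path in
Littelmann's model. This use of the area, the unfolding of the maximal path and
the appeal to polytopes of torus orbits are taken from \cite{OAI}, where they
are applied in types $A$ and $D$. They are in the spirit of the largest lift of
\cite{KT}. We carry the argument out for all root systems and supplement it
with an integrality statement, Lemma \ref{exposed}. This gives Part 1. It also
shows that the multiplier is needed only when $\tau$ comes from a proper
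semisimple subgroup of maximal rank.

In the second step we use that subgroup to produce an invariant. A triple of
weighted flags defines a principal bundle over $\PP^1$, and a trivial bundle
yields a solution of {\bf Q4}. If none of the bundles is trivial, we show that
a certain differential equation has solutions which are polynomial in a
parameter. At a triple of flags coming from the subgroup this is impossible,
because the leading term of the equation is not nilpotent.

\medskip
This paper is organized as follows.

In chapter \ref{paths} we carry out the first step and prove Part 1 of Theorem
\ref{main}.

In chapter \ref{bundles} we construct the bundles and the differential
equation.

In chapter \ref{gl} we determine the generic bundle for the group $GL(n)$.

In chapter \ref{small} we prove Parts 2 and 3, and in chapter \ref{e8} we prove
Part 4.

\section{Paths of maximal area}\label{paths}

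From now on $R$ is irreducible, $\g$ is the simple complex Lie algebra with
root system $\Phi=R^\vee$, and $G$ is the adjoint group of $\g$, with maximal
torus $T$. We realize $\Phi$ in a Euclidean space $\a$ so that the long roots
have squared length $2$, and we put $\al^\vee=2\al/(\al,\al)$. We write
$W,P,Q$ for the Weyl group, the weight lattice and the root lattice, and $\rho$
for the half-sum of the positive roots. Let $\theta=\sum m_i\al_i$ now be the
highest root of $\Phi$. This does not change the set $\{1,m_1,\dots,m_\ell\}$.

We may assume that $G^\vee$ is simple and simply-connected, and we put
$S=Sol({\bf Q4})$. We will use the following facts from \cite{KLM}, which hold
for every root system. The set $S$ is a semigroup. The set $D=D(\Phi)$ is a
rational convex polyhedral cone. A rational triple belongs to $D$ if and only
if some positive multiple of it belongs to $S$.

\subsection{The path model}

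Fix a nonzero dominant weight $\mu$. The {\em Bruhat order} on $W\mu$ is
generated by the relations $u>s_\be u$, where $\be>0$ and $(u,\be)<0$. If $\be$
is simple, such a relation is a cover. For a simple reflection $s$, the maps
$u\mapsto\max(u,su)$ and $u\mapsto\min(u,su)$ preserve the order.

A {\em path} (of shape $\mu$) is a piecewise linear map $[0,1]\to\a$ with
velocities in $W\mu$. It is {\em monotone} if its successive velocities
decrease. A {\em $t$-chain} from $u$ to $v$ is a sequence of covers
$u=u_0>\dots>u_n=v$, $u_i=s_{\be_i}u_{i-1}$, such that
$t(u_i,\be_i^\vee)\in\Z$ for all $i$. An {\em LS path} is a monotone path which
has, at each break time $t$, a $t$-chain from the incoming to the outgoing
velocity. We write $\nu^*$ for the dominant element of $W(-\nu)$.

\begin{thm}[Littelmann, \cite{Li}]\label{litt}
Let $\la,\nu$ be dominant weights. Then $(\la,\mu,\nu^*)\in S$ if and only if
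$\De$ contains an LS path from $\la$ to $\nu$.
\end{thm}

For $u\ge v$ let $Y_u^v\subset\PP(V_\mu)$ be the Richardson variety, that is,
the intersection of the Schubert variety of $u$ with the opposite Schubert
variety of $v$. It is irreducible, and its $T$-fixed points are the weight
lines of the elements $z$ with $u\ge z\ge v$. The standard monomial basis for
$Y_u^v$ gives:

\begin{thm}[Lakshmibai and Littelmann, \cite{LL}]\label{ll}
Every weight of the linear span of $Y_u^v$ is the endpoint of an LS path which
starts at $0$ and all of whose velocities $z$ satisfy $u\ge z\ge v$.
\end{thm}

\begin{dfn}
A pair $u>v$ is {\em exposed} if there is a linear function $L$ on $\a$ such
that $L(u)=L(v)>L(z)$ whenever $u>z>v$.
\end{dfn}

\begin{lem}\label{exposed}
If $u>v$ is exposed, then $v=s_\be u$ for a positive root $\be$. If moreover
$0<t<1$ and $t(v,\be^\vee)\in\Z$, then there is a $t$-chain from $u$ to $v$.
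\end{lem}
\proof A generic point of $Y_u^v$ has nonzero components of weights $u$ and
$v$. So the weight polytope of the closure of its $T$-orbit has $u$ and $v$
among its vertices, and the other vertices $z$ satisfy $u>z>v$. Hence the
segment from $u$ to $v$ is an edge, and $Y_u^v$ contains a $T$-invariant curve
joining the two fixed points. Such a curve in a flag variety is an orbit of the
subgroup $SL(2)$ of a root $\be$. This proves the first assertion.

The curve spans the $SL(2)$-module with the weights $v,v-\be,\dots,u$. One of
them is $v-t(v,\be^\vee)\be=tu+(1-t)v$. Consider the LS path with this endpoint
given by Theorem \ref{ll}. Applying $L$, we see that its only velocities are
$u$ and $v$. Therefore it passes from $u$ to $v$ at the time $t$. \qed

\subsection{Folding and unfolding}

An element $g\in W$ {\em sorts} $y\in\a$ if $gy\in\De$. A path is {\em
positive} if at every break, from a velocity $u$ to a velocity $v$, we have
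$gu>gv$ for all $g$ which sort the break point. An element which sorts a point
close to $y$ also sorts $y$. So positivity survives small displacements of the
break points.

\begin{lem}\label{fold}
The projection of a positive path to $\De=\a/W$ is monotone. Every monotone
path $\pi$ in $\De$ is the projection of a positive path which has the same
initial point and no more breaks than $\pi$.
\end{lem}
\proof Let a positive path have the velocities $u,v$ (possibly equal) just
before and after a point $y$. Let $g$ sort $y$, and let $W_I$ be the stabilizer
of $gy$. The incoming velocity of the projection is the $I$-antidominant
element of $W_Igu$, which is the largest element of this orbit. The outgoing
velocity is the smallest element of $W_Igv$. Since $gu\ge gv$, the first
assertion follows.

Now let $\pi$ pass from $u$ to $v$ at a point with stabilizer $W_I$. Then $u$
is $I$-antidominant. Let $hv$, $h\in W_I$, be $I$-antidominant. Applying the
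maps $\max(\cdot,s\,\cdot)$, $s\in I$, we get $u\ge hv$. On $I$-antidominant
vectors, an element $h'\in W_I$ acts as the composition of the maps
$\min(\cdot,s\,\cdot)$ along a reduced word for $h'$. Hence $h'u\ge h'hv$. So,
if we apply $h$ to the rest of the path, the break either disappears or becomes
positive. We do this at all the breaks, beginning with the last. \qed

\subsection{The breaks of a maximal path}

Let $\la,\nu$ be rational points such that $(\la,\mu,\nu^*)\in D$. The monotone
paths in $\De$ from $\la$ to $\nu$ form a compact set. It is nonempty, as we
see by rescaling an LS path for a multiple of the triple. Choose $\pi$ in this
set with the largest {\em area} $\int_0^1(\rho,\pi(t))\,dt$. Let $p$ be a
positive lift of $\pi$ as in Lemma \ref{fold}, with velocities $u_0,\dots,u_n$
and break times $t_1<\dots<t_n$. Putting $e_j=u_j-u_{j-1}$, we have
\begin{equation}\label{p}
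p(t)=\la+tu_0+\sum_j\max(t-t_j,0)\,e_j,\qquad
p(1)=\la+u_n-\sum_jt_je_j=w\nu
\end{equation}
for some $w\in W$. For fixed $\mu$ there are finitely many possibilities for
$(w,u_0,\dots,u_n)$.

\begin{lem}[cf. \cite{OAI}]\label{area}
Suppose that $(\la,\nu)$ lies outside a certain finite union of proper affine
subspaces, which depends only on $\mu$. Then $e_1,\dots,e_n$ is a basis of
$\a$, each point $p(t_j)$ is sorted by a unique $g_j\in W$, and the pairs
$g_ju_{j-1}>g_ju_j$ are exposed.
\end{lem}
\proof Choose a piecewise constant function $g(t)\in W$ which sorts $p(t)$, and
set
$$
F_e(a)=\int_a^1(t-a)\,(\rho,g(t)e)\,dt,\qquad e\in\a .
$$
This is a $C^1$ function of $a$, linear in $e$, and $F_e''(a)=(\rho,g(a)e)$ off
a finite set. If $gu>gv$ for all $g$ which sort $p(t_j)$, then $F_{v-u}$ is
strictly convex near $t_j$. For any path $q$, the area of its projection is at
least $\int_0^1(\rho,g(t)q(t))\,dt$, with equality for $q=p$.

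Suppose that $\sum c_je_j=0$ is a nontrivial relation. For small $|s|$,
replacing $t_j$ by $t_j+sc_j$ gives a positive path with the same endpoints.
The lower bound for its area is a constant plus $\sum F_{e_j}(t_j+sc_j)$. This
is strictly convex in $s$, which contradicts maximality. So the $e_j$ are
linearly independent.

If $n<\ell$, then (\ref{p}) confines $w\nu-\la$ to a proper affine subspace. We
exclude these subspaces. Then $n=\ell$, and $t_j$ and $p(t_j)-\la$ are affine
functions of $w\nu-\la$. Therefore the condition that $p(t_j)$ lie on a given
wall is also a proper affine condition on $(\la,\nu)$, and we exclude it as
well.

It remains to show that the pairs are exposed. Fix $j$ and define a linear
function by
$$
L(e)=\sum_ic_iF'_{e_i}(t_i)-F'_e(t_j),\qquad\hbox{where } e=\sum_ic_ie_i .
$$
Then $L(e_j)=0$. Let $g_ju_{j-1}>g_jz>g_ju_j$ and write
$z-u_{j-1}=\sum c_ie_i$. For small $s>0$ move the break times to
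$t_i'=t_i+sc_i$, and use the velocity $z$ on the interval $[t_j'-s,t_j']$. The
new path is positive and has the same endpoints. The lower bound for its area
is a constant plus
$$
\sum_{i\ne j}F_{e_i}(t_i')+F_{z-u_{j-1}}(t_j'-s)+F_{u_j-z}(t_j').
$$
This function of $s$ is strictly convex and does not exceed its value at $s=0$.
Hence its derivative at $0$, which equals $L(z-u_{j-1})$, is negative. \qed

\subsection{Reduction to subgroups of maximal rank}

Let $\Phi_j\subset\Phi$ consist of the roots in which the coefficient of
$\al_j$ is divisible by $m_j$. Its Dynkin diagram is obtained from the extended
diagram of $\Phi$ by deleting $\al_j$. The group $Q/Q(\Phi_j)$ is cyclic of
order $m_j$ and is generated by $\al_j$.

\begin{prop}\label{reduction}
Let $\tau\in D\cap\La$ and $\tau\notin S$. Then there are an index $j$ and a
triple $\tau'\in D(\Phi_j)$, with $\tau_i'\in W\tau_i$, such that $a\tau\in S$,
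where $a$ is the order of $\tau_1'+\tau_2'+\tau_3'$ in $Q/Q(\Phi_j)$.
\end{prop}
\proof Write $\tau=(\la,\mu,\nu^*)$. Since $\tau\notin S$, we have $\mu\ne0$.
The pairs $(\tilde\la,\tilde\nu)$ with $(\tilde\la,\mu,\tilde\nu^*)\in D$ form
a convex set. It has nonempty interior, because it contains
$(\tilde\la,\tilde\la+u)$ for all $u\in W\mu$ when $\tilde\la$ is far from the
walls. Hence $(\la,\nu)$ is the limit of a sequence of rational pairs
$(\tilde\la,\tilde\nu)$ to which Lemma \ref{area} applies. Consider the
corresponding paths $\pi$ and $p$. By Lemma \ref{exposed} there are roots
$\be_1,\dots,\be_\ell$, forming a basis of $\a$, such that
\begin{equation}\label{signs}
u_j=s_{\be_j}u_{j-1},\qquad (u_j,\be_j)>0,\qquad (p(t_j),\be_j)>0 .
\end{equation}
Put $n_j=t_j(u_j,\be_j^\vee)$, so that $t_je_j=n_j\be_j$.

We divide the breaks of $\pi$ into {\em steps} of two kinds. A break of $p$
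gives one exposed step. Any other break of $\pi$ goes from the largest to the
smallest element of a $W_I$-orbit. We divide it into covers $u>s_\al u$, where
$\al$ is simple and $(\pi(t),\al)=0$. By (\ref{p}), at such a cover
\begin{equation}\label{intercept}
\pi(t)-tu\in W(\tilde\la-n_1\be_1-\dots-n_i\be_i)\quad\hbox{for some } i .
\end{equation}
Pass to a subsequence along which all the discrete data are constant and all
the times converge. We keep the notation $n_j$ for the limits. Then
$$
\la+u_\ell-w\nu=\sum n_j\be_j .
$$
Let $a$ be the order of this element of $Q$ modulo the lattice $Q'$ spanned by
the $\be_j$. Thus $an_j\in\Z$ for all $j$.

Multiply the limit of the paths $\pi$ by $a$. We get a monotone path of shape
$a\mu$ in $\De$ from $a\la$ to $a\nu$. Consider a step whose limiting time $t$
lies in $(0,1)$. If it is of the first kind, it has a $t$-chain by Lemma
\ref{exposed}, since $an_j\in\Z$. If it is of the second kind, then
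$a(\pi(t)-tu)\in P$ in the limit, by (\ref{intercept}). Pairing with $\al^\vee$
gives $t(au,\al^\vee)\in\Z$, so the step is itself a $t$-chain. Concatenating
the chains of simultaneous steps, we see that the path is an LS path. By
Theorem \ref{litt}, $a\tau\in S$.

Choose a character of $Q/Q'$ which is injective on the subgroup generated by
$\sum n_j\be_j$. The roots on which it is trivial form a subsystem $\Phi'$ of
rank $\ell$ containing the $\be_j$. Write the character as
$\exp(2\pi\sqrt{-1}(\cdot,y))$. Then $y$ is a vertex of the affine Coxeter
complex. So, up to the action of $W$, we have $\Phi'=\Phi_j$ for some $j$, and
the kernel of the character in $Q$ is $Q(\Phi_j)$.

By (\ref{signs}), each path $p$ of our sequence is also a positive path for the
root system $\Phi'$. Its projection to a chamber of $\Phi'$ is monotone and has
rational break times, so a multiple of the projection is an LS path. As
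$D(\Phi')$ is closed, the $\Phi'$-dominant representatives of $\la$, $u_\ell$
and $-w\nu$ form a triple in $D(\Phi')$. Passing to these representatives does
not change the sum modulo $Q(\Phi')$. \qed

\medskip
Since $a$ divides $m_j$, this proves Part 1 of Theorem \ref{main}.

\section{Weighted flags and bundles over the projective line}\label{bundles}

\subsection{The bundle of a triple of flags}

Fix distinct points $z_1,z_2,z_3\in\C$, and let $Z$ be the divisor which they
form on $\PP^1$. Near $z_i$ we use the coordinate $t=z-z_i$. The canonical
bundle is denoted by $\Omega$. Thus $\Omega(Z)\cong\O(1)$.

Let $V$ be a vector space with three decreasing $\Z$-filtrations $F_i^\bullet$.
The jumps of $F_i^\bullet$, counted with multiplicities, are the {\em weights}
at $z_i$. We define a vector bundle $\cV$ as follows. Its sections are the
$V$-valued functions which are regular off $Z$ and whose expansion at $z_i$ has
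the form $\sum v_kt^k$ with $v_k\in F_i^{-k}$. The degree of $\cV$ is the sum
of all the weights. Differentiation gives a connection
$d:\cV\to\cV\otimes\Omega(Z)$. Its residue at $z_i$ is semisimple, and its
eigenvalues are the negatives of the weights.

A subbundle $\cF\subset\cV$ has an $\O$-linear {\em second fundamental form}
$\cF\to(\cV/\cF)(1)$, induced by $d$. This form vanishes exactly when $\cF$ is
the bundle $\cV_U$ of a subspace $U\subset V$ with the induced filtrations. We
then call $\cF$ {\em flat}. The triple of filtrations is {\em semistable} if no
flat subbundle has larger slope than $\cV$.

We identify $\a$ with its dual. Then the cocharacter lattice $P^\vee$ of $T$
and the coroot lattice $Q^\vee$ become sublattices of $P$ and $Q$. They are
equal to $P$ and $Q$ in the simply-laced case. For $F_4$ we have
$2P\subset P^\vee=Q^\vee$.

Let $\si$ be a triple of dominant elements of $P^\vee$ with sum in $Q^\vee$.
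Let $P_i\subset G$ be the parabolic subgroup of $\si_i$ and put
$X=\prod G/P_i$. A point $x=(g_iP_i)$ defines a $G$-bundle $\cE_x$: we modify
the trivial bundle at each $z_i$ by $g_it^{-\si_i}$. Its adjoint bundle $\cA_x$
is the bundle of $\g$, filtered by the eigenvalues of the elements
$\Ad(g_i)\si_i$. We write $\cA_{x,i}$ for the completed stalk at $z_i$.

By Grothendieck's theorem \cite{Gr}, $\cE_x$ is induced from $\O(1)$ by a
cocharacter $\de$, unique up to $W$, which we call its {\em type}. It is
congruent to $\sum\si_i$ modulo the coroot lattice, so $\de\in Q^\vee$. We have
$$
\cA_x\cong\O^\ell\oplus\bigoplus_{\al\in\Phi}\O((\al,\de)).
$$
A nonzero dominant $\de\in Q^\vee$ satisfies $(\theta,\de)\ge2$. Hence
$h^0(\cA_x\otimes\Omega)=h^1(\cA_x)$ is positive unless $\cE_x$ is trivial. It
equals $1$ if $\de$ is a long root.

\subsection{A trivial bundle gives a solution of Problem Q4}

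The invariant in the next proposition is the pull-back of the theta function of
level one, see \cite{KNR, Fa}. We write $h^\vee$ for the dual Coxeter number,
so that $\sum_{\al\in\Phi}(\al,y)\al=2h^\vee y$ for all $y\in\a$.

\begin{prop}\label{theta}
If $\cE_x$ is trivial for some $x\in X$, then $\si\in S$.
\end{prop}
\proof For large $M$ the cohomology of $\cA_x(-\infty)$ is computed by the map
$$
\g\otimes H^0(\O(MZ-\infty))\longrightarrow
\bigoplus_it^{-M}\g[[t]]/\cA_{x,i}
$$
between spaces of equal dimension. Its determinant $f$ is nonzero at $x$
exactly when $\cE_x$ is trivial. The $i$-th summand on the right is a
homogeneous bundle over $G/P_i$. At the base point its determinant has the
weight $\sum_\al(M-(\al,\si_i))\al=-2h^\vee\si_i$. Thus $f$ is a nonzero
invariant section of ${\mathbb L}^{2h^\vee}$, where ${\mathbb L}$ is the line
bundle over $X$ whose space of sections is
$(V_{\si_1}\otimes V_{\si_2}\otimes V_{\si_3})^*$.

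The divisor of $f$ is pulled back from the smooth stack of topologically
trivial $G$-bundles over $\PP^1$. In that stack the bundles of type $\de$ have
codimension $h^1(\cA)$, where $\cA$ is their adjoint bundle. Suppose that $\de$
is dominant and this codimension is $1$. Then $(\theta,\de)=2$, and the base of
the versal deformation is the line $H^1(\cA)$, on which $T$ acts with the
weight $-\theta$. On $\det H^1(\cA(-1))\otimes\det H^0(\cA(-1))^*$ it acts with
the weight $-2h^\vee\de$. By equivariance, the order of vanishing $n$ of the
determinant satisfies $n\theta=2h^\vee\de$. Pairing with $\theta$, we get
$n=2h^\vee$.

So the divisor of $f$ is $2h^\vee$ times an effective $G$-invariant divisor.
Since the Picard group of $X$ is torsion-free, the latter is the divisor of a
section of ${\mathbb L}$. This section spans a one-dimensional $\g$-module and
is therefore invariant. \qed

\subsection{Polynomial forms}

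We regard $G$ as a group of matrices by means of the adjoint representation.

\begin{dfn}
A holomorphic $\g$-valued $1$-form $\phi$ on a disk is {\em polynomial} if the
equation $g^{-1}dg=s\phi$ has a $G$-valued solution whose entries are
polynomials in the parameter $s$, with holomorphic coefficients.
\end{dfn}

\begin{thm}\label{flow}
Suppose that $\si\notin S$ and that the type of $\cE_x$ is a long root. Then
every $\phi\in H^0(\cA_x\otimes\Omega)$ is polynomial on every disk in
$\PP^1\setminus Z$.
\end{thm}
\proof By Proposition \ref{theta}, no bundle of our family is trivial. So the
points $x$ with $h^0(\cA_x\otimes\Omega)=1$ form an open subset of $X$, and the
pairs $(x,\phi)$ form a line bundle $\tilde X$ over it. We view $\phi$ as a
rational $\g$-valued form.

We first show that for $(x,\phi)\in\tilde X$ all the residues of $\phi$ vanish.
Let $y\in\g$. Move the $i$-th flag of $x$ by $\exp(\eps y)$, keep the other two
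fixed, and extend $\phi$ to a section of $\tilde X$ over this curve. Let
$\dot\phi$ be its derivative at $\eps=0$. Then $\dot\phi$ is a regular section
of $\cA_x\otimes\Omega$ away from $z_i$, and $\dot\phi-[y,\phi]$ is a regular
section at $z_i$. The type $\de$ defines a global section $h$ of $\cA_x$ with
$[h,\phi]=2\phi$. Let $B$ be the Killing form, which is regular on $\cA_x$. The
only possible pole of $B(h,\dot\phi)$ is $z_i$, whence
$$
0=\Res_{z_i}B(h,[y,\phi])=-2B(y,\Res_{z_i}\phi).
$$
As $y$ is arbitrary, $\Res_{z_i}\phi=0$.

Fix $z_0\notin Z$. The function $\psi=\int_{z_0}^z\phi$ is therefore rational.
Let $c_i\in\g$ be the constant term of its expansion at $z_i$. Termwise
integration shows that $\psi-c_i\in\cA_{x,i}$. Hence
$$
[\psi,\phi]-[c_i,\phi]\in\cA_{x,i}\,dt,\qquad i=1,2,3.
$$
These are the linearized equations of $\tilde X$. Thus there is a holomorphic
vector field on $\tilde X$ which moves the $i$-th flag by $c_i$ and the form by
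$[\psi,\phi]$. Let $(x_s,\phi_s)$, with $|s|$ small, be its integral curve
through $(x,\phi)$, and let $\psi_s$ be the corresponding primitives. For
$z\notin Z$ define $g_s(z)\in G$ by
$$
\partial_sg_s=\psi_sg_s,\qquad g_0=1.
$$
Then $\phi_s=g_s\phi g_s^{-1}$, because both sides satisfy the same
differential equation in $s$. It follows that
$\partial_s(g_s^{-1}dg_s)=g_s^{-1}(d\psi_s)g_s=\phi$. So $g_s$ is a
{\em single-valued} solution of $g^{-1}dg=s\phi$ on $\PP^1\setminus Z$, with
$g_s(z_0)=1$.

In a local frame of $\cE_x$ at $z_i$, this equation has a simple pole whose
residue does not depend on $s$. Hence $g_s$ is meromorphic at $z_i$, and the
order of its pole is bounded by a number $M$ independent of $s$. The
coefficient of $s^n$ in $g_s$ therefore has at most $3M$ poles. Being an
$n$-fold iterated integral of $\phi$, it vanishes to order at least $n$ at
$z_0$. So it is zero for $n>3M$. \qed

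\medskip
The next lemma is a form of a standard growth criterion for connections,
cf.\ \cite{Ka}. A similar rescaling of nilpotent Higgs fields is used in
\cite{DS}. For a rational $\xi\in\a$ let $\g(j)$ be the $j$-eigenspace of
$\operatorname{ad}\xi$.

\begin{lem}\label{wkb}
Let $\phi$ be polynomial and let $h$ be a holomorphic map from the disk to $G$.
Write $h^{-1}dh=A\,dz$ and $h^{-1}\phi h=C\,dz$. Suppose that
$A\in\bigoplus_{j\ge-1}\g(j)$ and $C\in\g(\kappa)$, where $\kappa>0$. Let
$A_{-1}$ be the component of $A$ in $\g(-1)$. Then $A_{-1}+C$ is nilpotent at
every point.
\end{lem}
\proof The matrix $Y=gh$ satisfies $Y'=Y(A+sC)$. Choose a sufficiently
divisible natural number $N$, put $s=y^{N(\kappa+1)}$, and replace $Y$ by
$Yy^{N\xi}$. Now $Y$ and $Y^{-1}$ are Laurent polynomials in $y$, and
$$
Y^{-1}Y'=y^N(A_{-1}+C)+\hbox{lower powers of } y.
$$
By induction, the coefficient of $y^{Nn}$ in $Y^{-1}Y^{(n)}$ is
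$(A_{-1}+C)^n$. But the degree of $Y^{-1}Y^{(n)}$ in $y$ is bounded
independently of $n$. \qed

\section{The generic bundle for $GL(n)$}\label{gl}

In this chapter we prove the following theorem. The proof adapts a dimension
count of Schofield \cite{Sc}, see also \cite{CB, Be}.

\begin{thm}\label{balanced}
Fix the weights of three filtrations of $V$, and suppose that some triple with
these weights is semistable. Then for a generic triple the degrees of the line
bundle summands of $\cV$ differ by at most $1$.
\end{thm}

Let $\cP=H^0(\O(MZ))$, where $M$ is large. We filter $\cP$ by the orders of
functions at $z_1,z_2,z_3$. We will need:

\begin{thm}[Eisenbud and Harris, \cite{EH}]\label{eh}
In a Grassmannian of subspaces $L\subset\cP$, Schubert varieties defined by
orders of vanishing at distinct points of $\PP^1$ intersect properly. In
particular, only finitely many $L$ have a given Wronskian, up to a scalar.
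\end{thm}

For a space $Y$ with three filtrations, let $H^0(Y)$ and $H^1(Y)$ be the kernel
and the cokernel of $Y\to\bigoplus_iY/F_i^0Y$. Put
$\chi(Y)=\dim Y-\sum_i\dim Y/F_i^0Y$. The number $\chi$ depends only on the
weights, and it is additive with respect to a subspace and the quotient by it.
If there is a bijection $Y\to Y'$ which maps each $F_i^aY$ into $F_i^aY'$, then
$\chi(Y)\le\chi(Y')$. Since $M$ is large, $H^k(\cV)=H^k(V\otimes\cP)$ for
$k=0,1$.

\begin{lem}\label{schofield}
Suppose that for some triple with the given weights, the bundle of every
nonzero quotient of $V$ has slope at least $-1$. Then $H^1(\cV)=0$ for a
generic triple.
\end{lem}
\proof We use induction on $n=\dim V$. The hypothesis is an open condition, so
it holds generically. Let $h^0,h^1$ be the generic dimensions of the cohomology
groups. If $h^0=0$, then $h^1=-\deg\cV-n\le0$.

Suppose that $h^0>0$. Consider the irreducible variety of pairs consisting of a
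generic triple and a nonzero $v\in H^0(V\otimes\cP)$. Let $U\subset V$ and
$L\subset\cP$ be the smallest subspaces with $v\in U\otimes L$. Put $C=V/U$ and
$N=\cP/L$. On a dense open set of pairs, the number $r=\dim U=\dim L$ and the
weights of $U$ and $L$ are constant.

We count these pairs by choosing $L$ first. By Theorem \ref{eh} it depends on
at most $\chi(L^*\otimes N)$ parameters. The choice of $v$ adds $nr$
parameters. On the $i$-th filtration, prescribing the weights of $U$ is a
Schubert condition of codimension $\dim(U^*\otimes C)/F_i^0$. The further
condition $v\in F_i^0(U\otimes L)$ concerns only the induced filtration of $U$.
It has codimension $\dim(U\otimes L)/F_i^0$, because $GL(U)$ is transitive both
on these filtrations and on the tensors of rank $r$. As $nr=r(n-r)+r^2$, we get
$$
h^0\le\chi(L^*\otimes N)+\chi(U^*\otimes C)+\chi(U\otimes L).
$$
The tensor $v$ defines bijections $L^*\to U$ and $U^*\to L$ which map the
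filtrations into each other. Hence
$$
h^0\le\chi(U\otimes N)+\chi(C\otimes L)+\chi(U\otimes L)
=\chi(V\otimes\cP)-\chi(C\otimes N),
$$
that is, $h^1\le-\chi(C\otimes N)$.

The space $C$ satisfies the hypothesis of the lemma and $\dim C<n$. So there is
a space $C'$ with the same weights such that $H^1(C'\otimes\cP)=0$. Then its
quotient $H^1(C'\otimes N)$ vanishes too. Therefore
$\chi(C\otimes N)=\chi(C'\otimes N)\ge0$, and $h^1=0$. \qed

\medskip\noindent
{\it Proof of Theorem \ref{balanced}:} Shift one filtration so that the slope
of $\cV$ lies in $[0,1)$. Lemma \ref{schofield} applies to $\cV(-1)$ and to
$\cV^*$. Hence, generically, all the degrees are $0$ or $1$. \qed

\section{The saturation factors for $F_4$, $E_6$ and $E_7$}\label{small}

\subsection{Flags which come from a subgroup of maximal rank}

By Proposition \ref{reduction}, Parts 2--4 of Theorem \ref{main} hold unless
$a=m_j$ and $\Phi_j$ is one of the five subsystems in the table below. It
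remains to show that $k\tau\in S$ in these cases, with $k$ as in the table. A
tilde marks a component which consists of short roots.
\begin{equation}\label{tab}
\begin{array}{|c|c|c|c|c|c|}
\hline
\Phi & m_j & \Phi_j & k & \hbox{classes} & (\de,\de)\\ \hline
F_4 & 3 & A_2+\tilde A_2 & 2 & \pm1,\ \pm1 & 2/3+4/3\\ \hline
F_4 & 4 & A_3+\tilde A_1 & 2 & 2,\ 1 & 1+1\\ \hline
E_6 & 3 & A_2+A_2+A_2 & 2 & \pm1,\ \pm1,\ \pm1 & 2/3+2/3+2/3\\ \hline
E_7 & 4 & A_3+A_3+A_1 & 2 & 2,\ 2,\ 0 & 1+1+0\\ \hline
E_8 & 5 & A_4+A_4 & 12 & \pm1,\ \pm2 & 4/5+6/5\\ \hline
\end{array}
\end{equation}

We now explain the last two columns. The triple $\si=k\tau$ satisfies the
assumptions of chapter \ref{bundles}. Let $H\subset G$ be the connected
subgroup with root system $\Phi_j$. It is covered by a product of groups
$SL(V)$. The vector $k\sum\tau_i'$ is congruent to $kb\al_j$ modulo the coroot
lattice of $H$, where $b$ is prime to $m_j$. For each factor $SL(n)$ it
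therefore has a class in the quotient $\Z/n$ of the coweight lattice by the
coroot lattice. We read these classes off the extended Dynkin diagram. For
$F_4$ note that $2\al_j=2\al_j^\vee$ in the first row and $2\al_j=\al_j^\vee$
in the second. For $E_8$ we order the two factors as in the table.

Let $x\in X$ be given by generic $H$-conjugates of the cocharacters $k\tau_i'$.
For each factor $SL(V)$ we get three filtrations of $V$. We shift their weights
so that they are integers and $c=\deg\cV$ satisfies $0\le c<n=\dim V$. Then $c$
represents the class in the table. Since $\tau'\in D(\Phi_j)$, these triples of
filtrations are semistable, see \cite{Kl, KLM}. By Theorem \ref{balanced},
$$
\cV\cong\O(1)^c\oplus\O^{n-c}.
$$
We call $\cT=\O(1)^c$ the {\em top} of $\cV$.

The bundle $\cE_x$ is induced from an $H$-bundle. Let $\de$ be the $H$-dominant
type of the latter. On each factor, $\de$ is the $c$-th fundamental coweight,
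or zero if $c=0$. This component has squared length $c(n-c)/n$, doubled if the
roots of the factor are short. So in all five cases $\de$ is a vector of
squared length $2$ in $Q^\vee$, that is, {\em a long root}.

The root space $\g_\de$ is preserved by the parabolic subgroup of $H$ defined
by $\de$. Hence a choice of a $c$-dimensional subspace in each $V$ determines a
line in $\g$. A generator $\phi$ of $H^0(\cA_x\otimes\Omega)$ vanishes nowhere
and takes values in the line determined by the tops. By Theorem \ref{flow}:
\begin{equation}\label{goal}
\hbox{if $\phi$ is not polynomial, then $k\tau\in S$.}
\end{equation}

\subsection{Cyclic subbundles}

A complete flag of subbundles $\cF_1\subset\dots\subset\cF_n=\cV$, over $\PP^1$
or over a disk, is {\em osculating} if $d$ maps each $\cF_l$ into
$\cF_{l+1}(1)$ and all the induced maps
$$
b_l:\cF_l/\cF_{l-1}\to(\cF_{l+1}/\cF_l)(1)
$$
are nonzero.

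\begin{dfn}
A subbundle of rank $c>0$ is {\em cyclic} if it belongs to an osculating flag,
or if $n=4$, $c=2$ and its second fundamental form is invertible.
\end{dfn}

The element which appears in the next proof is a cyclic element in the sense of
Kostant \cite{Ko}, for a subalgebra of $\g$.

\begin{lem}\label{cyclic}
Suppose that for each factor with $c>0$ we are given a cyclic subbundle of rank
$c$ over a disk in $\PP^1\setminus Z$. Then a nonzero form with values in the
line determined by these subbundles is not polynomial.
\end{lem}
\proof Shrink the disk so that the form and the maps $b_l$ have no zeros. We
choose $h$ and $\xi$ for Lemma \ref{wkb} factor by factor. For an osculating
flag, let $h$ be a frame adapted to it and let $\xi$ take the value $1$ on each
simple root. For a cyclic subbundle of the second kind, with frame $f_1,f_2$,
let $h$ be a scalar multiple of $(f_1,f_2,f_1',f_2')$ and let $\xi$ be the
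second fundamental coweight. If $c=0$, take $h=1$ and $\xi=0$.

Then $N=A_{-1}+C$ is a sum of nonzero root vectors, for the roots in a set
$\{\de\}\cup(-\Sigma)$. On a factor of the first kind $\Sigma$ consists of the
simple roots. On a factor of the second kind it consists of
$\epsilon_1-\epsilon_3$ and $\epsilon_2-\epsilon_4$. In all cases $\de$ is a
combination of all the elements of $\Sigma$ with positive coefficients. So the
$T$-orbit of $N$ is closed, and we may replace $N$ by a vector of least norm in
this orbit.

No difference of two elements of $\{\de\}\cup(-\Sigma)$ is a root: the
subsystem $\Phi_j$ is closed, and $\de+\al$ is longer than $\de$ for
$\al\in\Sigma$. Hence $[N,N^*]$ lies in the Lie algebra of $T$, where $N^*$ is
the adjoint with respect to the compact form. By minimality it is also
orthogonal to this algebra. So $N$ is a nonzero normal matrix and is not
nilpotent. Lemma \ref{wkb} now applies. \qed

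\begin{lem}\label{tops}
Let the triple of filtrations be semistable and
$\cV\cong\O(1)^c\oplus\O^{n-c}$, where $(n,c)$ is $(2,1)$, $(3,1)$, $(3,2)$ or
$(4,2)$. Then the top $\cT$ is cyclic.
\end{lem}
\proof By semistability $\cT$ is not flat. Its second fundamental form
$\O(1)^c\to\O(1)^{n-c}$ is thus a nonzero constant matrix. This settles the
case $(2,1)$. In the case $(3,1)$, the subbundle $\cF_2=\cT+d\cT$ has slope
$1/2>1/3$, so it is not flat either. The case $(3,2)$ is dual to this one.

In the case $(4,2)$ we may assume that the matrix has rank $1$. Let
$\cF_1\cong\O(1)$ be its kernel, and put $\cF_2=\cT$, $\cF_3=\cT+d\cT$. These
subbundles have the slopes $1,1,2/3$. None of them is flat, so the flag is
osculating. \qed

\medskip
Lemmas \ref{cyclic} and \ref{tops}, together with (\ref{goal}), show that
$2\tau\in S$ in the first four rows of the table (\ref{tab}). This proves Parts
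2 and 3 of Theorem \ref{main}.

\section{The saturation factor for $E_8$}\label{e8}

In this chapter we treat the last row of the table (\ref{tab}). Assume that
$12\tau\notin S$. Then $\phi$ is polynomial for generic triples of filtrations,
and we will derive a contradiction. Here a top need not be cyclic, and we will
use the divisibility of the weights.

Call the two factors $SL(V)$ and $SL(V')$. Replacing $V$ or $V'$ by its dual if
necessary, we have
$$
\cV\cong\O(1)\oplus\O^4,\qquad\cV'\cong\O(1)^2\oplus\O^3 .
$$
The form $\phi$ takes values in the $H$-submodule $V\otimes\bigwedge^2V'$ of
$\g$. On this submodule the bracket of $v\otimes y$ and $v_1\otimes y_1$ is a
multiple of $(v\wedge v_1)\otimes(y\wedge y_1)$.

At each $z_i$ the weights of $V$ are congruent to one another modulo $12$, and
so are the weights of $V'$. Before they were shifted, all these weights
belonged to $\frac{12}{5}\Z$. Together with semistability, this shows that
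\begin{equation}\label{div}
5\deg\cV_U-\dim U\quad\hbox{and}\quad5\deg\cV'_{U'}-2\dim U'
\quad\hbox{are negative multiples of $12$}
\end{equation}
for all proper nonzero subspaces $U\subset V$ and $U'\subset V'$. In
particular, all proper nonzero flat subbundles have degree at most $-2$, and
the degree of a flat hyperplane in $\cV$ is one of $-4,-16,-28,\dots$

\subsection{Counting osculating flags}

The notation and the lemma below apply to $V'$ as well as to $V$. Let $r_i$ be
the number of unordered pairs of equal weights at $z_i$. The variety of triples
of filtrations has dimension $30-\sum r_i$. Given an osculating flag
$\cF_\bullet$ over $\PP^1$ and a nonzero covector $\zeta\in V^*$, let
$$
f_\zeta:\cF_1\to\cV/\cV_{\ker\zeta}
$$
be the natural map of line bundles, and put $\eps_i(\zeta)=\ord_{z_i}f_\zeta$.

\begin{lem}\label{count}
Suppose that the bundle of a generic triple has an osculating flag for which
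$b_1b_2b_3b_4$ has at most $6$ zeros. Suppose that the divisors of the $b_l$ on
$\PP^1\setminus Z$ belong to a family of dimension at most $p$. Then
$6-\sum r_i\le p$.
\end{lem}
\proof Let $q$ be the weight of $V/\ker\zeta$ at $z_i$. Near $z_i$ the map
$t^q\zeta:\cV\to\O$ is onto. Let $e_1,\dots,e_5$ be a local frame adapted to
the flag. Then $te_l'\equiv b_le_{l+1}$ modulo $\cF_l$, and the operator
$t\,d/dt$ does not lower the order of a function. By induction on $l$, all the
functions $t^q\zeta(e_l)$ have order at least
$\eps_i(\zeta)-\ord_{z_i}(b_1b_2b_3b_4)$. One of them is a unit, so
$0\le\eps_i(\zeta)\le6$.

Let $w$ be a rational section of $\cF_1$ whose divisor is supported at $z_1$.
There are finitely many possibilities for this divisor, and we fix one. The
order of $\zeta(w)$ at $z_i$ is then $\eps_i(\zeta)-q$ plus a known constant.
The weights are congruent modulo $12$, so this order determines $q$. Thus $w$
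determines the three filtrations.

Up to $GL(V)$, the function $w$ is determined by the space of its coordinates.
Off $Z$, the Wronskian of this space has the same divisor as
$b_1^4b_2^3b_3^2b_4$. By Theorem \ref{eh} the space depends on at most $p$
parameters. Hence $30-\sum r_i\le p+\dim PGL(V)=p+24$. \qed

\begin{lem}\label{first}
For a generic triple of filtrations of $V$ we have:

1. The top of $\cV$ is the first member of an osculating flag.

2. $\eps_i(\zeta)\le3$ for all $i$ and $\zeta$.

3. The number of zeros of $f_\zeta$ is congruent to $4$ modulo $12$. The
covectors for which it equals $4$ lie in finitely many subspaces of dimension
at most $2$.
\end{lem}
\proof 1. Successive derivatives of the top generate subbundles
$\cF_1\subset\cF_2\subset\dots$, until a flat one is reached. The degrees of
the successive quotients drop by at most $1$ at each step. So the degrees of
$\cF_1,\dots,\cF_4$ are at least $1,1,0,-2$. By (\ref{div}) none of them is
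flat.

2. The Wronskian $b_1^4b_2^3b_3^2b_4$ is a map
$\cF_1^{\otimes5}\to(\det\cV)(10)$, so it has $6$ zeros. Fix $i$ and let $w$
generate $\cF_1$ at $z_i$. Any two flags have a common adapted basis. So we can
choose a basis $\zeta_1,\dots,\zeta_5$ of $V^*$, adapted to the $i$-th
filtration, for which the functions $\zeta_l(w)$ have distinct orders. The
order of the Wronskian at $z_i$ is then $\sum_l\eps_i(\zeta_l)$.

Covectors $\zeta_l$ of equal weight have distinct values of $\eps_i$. So this
order is at least $r_i$. Equality means that for each weight, of multiplicity
$m$, these values are $0,\dots,m-1$. By Lemma \ref{count} the Wronskian has at
least $6-\sum r_i$ zeros off $Z$. Hence equality holds for every $i$, and
$\sum r_i\le6$. In particular $m\le4$ and $\eps_i(\zeta_l)\le3$. The expansion
of an arbitrary $\zeta$ involves some $\zeta_l$ of the same weight, and then
$\eps_i(\zeta)\le\eps_i(\zeta_l)$.

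3. The number of zeros is $-\deg\cV_{\ker\zeta}$, so the first assertion
follows from (\ref{div}). Let $q_i(\zeta)$ be the weights of $V/\ker\zeta$.
Their sum is at least $5$, with equality exactly when there are $4$ zeros. Fix
weights $q_i$ with sum $5$. The conditions $q_i(\zeta)\le q_i$ define a linear
subspace, and all its nonzero elements satisfy $q_i(\zeta)=q_i$. So this
subspace embeds in a graded piece of each of the three filtrations of $V^*$. If
its dimension were at least $3$, we would have $\sum r_i\ge9$. \qed

\medskip
We fix such a triple in $V$ for the rest of the chapter.

\subsection{The top of $\cV'$}

Consider a generic triple in $V'$, and let $\cT=\O(1)^2$ be the top. Its second
fundamental form is a nonzero constant matrix.

Suppose that this matrix has rank $1$. Let $\cF_1$ be its kernel, and put
$\cF_2=\cT$ and $\cF_3=\cT+d\cT$. These subbundles have degrees $1,2,2$. The
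subbundle $\cF_4$ generated by $\cF_3$ and $d\cF_3$ has degree at least $1$. By
(\ref{div}) the flag is osculating. This contradicts Lemmas \ref{cyclic} and
\ref{first}.

So the matrix has rank $2$. Then $\cF_4=\cT+d\cT$ has rank $4$ and degree $2$,
and $d$ induces an isomorphism
\begin{equation}\label{iso}
\cT\cong(\cF_4/\cT)(1).
\end{equation}
As $\cF_4$ is not flat, its second fundamental form is a nonzero map from
$\cF_4/\cT\cong\O^2$ to $\O(1)$. Let $\cF_3/\cT$ be its kernel. It has degree
$\eta-1$, where $\eta\in\{0,1\}$ is the number of zeros of the map. Let
$\cF_1\subset\cT$ correspond to this kernel under (\ref{iso}), and put
$\cF_2=\cF_1+d\cF_1$. Then $\deg\cF_1=\eta$, and over the whole of $\PP^1$
\begin{equation}\label{split}
\cF_3/\cF_1=\cF_2/\cF_1\oplus\cT/\cF_1\cong\O(\eta-1)\oplus\O(2-\eta).
\end{equation}

\begin{lem}\label{second}
The flag $\cF_\bullet$ is osculating. The maps $b_1,b_2,b_3,b_4$ have $0$,
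$4-2\eta$, $0$ and $\eta$ zeros respectively.
\end{lem}
\proof Suppose that $d$ does not map $\cF_2$ into $\cF_3(1)$. At a generic
point the plane $\cF_3/\cF_1$ then contains three distinct lines: the two
summands in (\ref{split}), and the kernel of the map to $(\cF_4/\cF_3)(1)$.

We apply Lemma \ref{wkb}. Take a frame adapted to the osculating flag of $\cV$
and to the flag $\cF_1\subset\cT\subset\cF_3\subset\cF_4$. Let $\xi$ vanish on
the second simple root of $SL(V')$ and equal $1$ on the other seven simple
roots of $H$.

The root $\de$ and the negatives of the simple roots of $H$ form an extended
base of $E_8$. Its branch node is the root on which $\xi$ vanishes. Give this
node the degree $0$ and the other eight nodes the degree $1$. We obtain a
$\Z/24$-grading of $\g$. The group $G_0$ of degree $0$ is generated by $T$ and
one $SL(2)$, and $A_{-1}+C$ has degree $1$. The part of degree $1$ is a sum of
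three planes and five lines. The planes belong to the neighbors of the branch
node, which have the marks $5,4,3$.

The components $v_5,v_4,v_3$ of $A_{-1}+C$ in the planes represent the three
distinct lines above. Its components $y_1,\dots,y_5$ in the lines are nonzero.
They are the four maps $b_l$ of $\cV$ and the second fundamental form of
$\cF_4$. If $n_l$ is the mark of the node of $y_l$, then
$$
\det(v_5,v_4)^3\det(v_5,v_3)^2\det(v_4,v_3)\prod_ly_l^{n_l}
$$
is a $G_0$-invariant polynomial which does not vanish on $A_{-1}+C$. But the
closure of the $G_0$-orbit of a nilpotent element of degree $1$ contains $0$,
see \cite{Vi}. This contradicts Lemma \ref{wkb}.

So $d$ maps $\cF_2$ into $\cF_3(1)$. Since $\deg\cF_2\ge-1$, this subbundle is
not flat, and $b_2\ne0$. The numbers of zeros follow from (\ref{iso}) and
(\ref{split}). \qed

\medskip
Put $\cN=\bigwedge^2\cF_2$. By (\ref{split}), $d$ maps $\cN$ into
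$(\cN\oplus\bigwedge^2\cT)(1)$. The first component is a connection on $\cN$
which is regular off $Z$. The second component is $b_2$.

\begin{lem}\label{match}
There are a covector $\zeta\in V^*$ and a nonzero rational section $\psi$ of
$\cN$ such that $(\zeta\otimes1)\phi=d\psi$.
\end{lem}
\proof On a small disk let $\psi$ be a nonzero horizontal section of $\cN$.
Then $d\psi$ is a nonzero form with values in $\bigwedge^2\cT$. So
$\phi=u\otimes d\psi$, where $u$ is a section of the top of $\cV$. The
nilpotent element $\Psi=u\otimes\psi$ commutes with $\phi$ and with $d\Psi$,
because $u\wedge u=0$ and $\psi\wedge\psi=0$. Replacing a solution $g$ by
$g\exp(-s\Psi)$, we see that the form
$$
\phi-d\Psi=-du\otimes\psi
$$
is also polynomial. If the values of $u'$ spanned $V$, then $u'$ would generate
an osculating flag. Since $\cF_2$ is cyclic, this would contradict Lemma
\ref{cyclic}. Hence $\zeta(u)$ is constant for some $\zeta\ne0$. The constant
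is nonzero by Part 1 of Lemma \ref{first}, and we may take it to be $1$. Then
$(\zeta\otimes1)\phi=d\psi$. Finally, $\psi$ is rational because
$b_2\psi=d\psi$ is rational. \qed

\subsection{The end of the proof}

We compare the zeros of $f_\zeta$, which is defined by $\cV$, with the zeros of
$b_2$, which is defined by $\cV'$. Off $Z$, the form $\phi$ and the horizontal
section $\psi$ have neither zeros nor poles. So Lemma \ref{match} shows that
$f_\zeta$ and $b_2$ have the same divisor there. By Lemmas \ref{first} and
\ref{second}, $f_\zeta$ has at most $4+9$ zeros, and hence exactly $4$.

\begin{lem}\label{local}
If $b_2$ vanishes at $z_i$, then $\eps_i(\zeta)=\ord_{z_i}b_2-1$.
\end{lem}
\proof In this proof we use the weights before the shift, that is, the
eigenvalues of $12\tau_i'$. For a vector-valued Laurent series put
$$
\val\Big(\sum v_kt^k\Big)=\min_k\big(k+\max\{a:v_k\in F_i^a\}\big).
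$$
Let $q$ be the weight of $V/\ker\zeta$. Since $\phi$ is a nonvanishing section
of $\cA_x\otimes\Omega$, we have $\val(\phi/dt)=0$. Lemma \ref{match} gives
$$
1+\eps_i(\zeta)-q=\val(t\psi')=\val(\psi)+\ord_{z_i}b_2 .
$$
As $\val(t\psi')>\val(\psi)$, the minimum which defines $\val(\psi)$ is
attained only at $k=0$. So $\val(\psi)$ is a weight of $\bigwedge^2V'$, and
$q+\val(\psi)$ is a weight of $V\otimes\bigwedge^2V'\subset\g$. Therefore
$1+\eps_i(\zeta)-\ord_{z_i}b_2$ is divisible by $12$. This number lies between
$-3$ and $3$, so it is zero. \qed

\medskip
Let $n$ be the number of points of $Z$ at which $b_2$ vanishes. Comparing the
$4$ zeros of $f_\zeta$ with the $4-2\eta$ zeros of $b_2$, we find that
$f_\zeta$ has $n+2\eta$ zeros at the other $3-n$ points of $Z$. It has at most
$3$ zeros at each of them. Hence
\begin{equation}\label{n}
n\le2-\eta .
\end{equation}

We now apply Lemma \ref{count} to $V'$. The number $\eta$ and the orders of the
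$b_l$ at the points $z_i$ are constant on a dense open set of triples. By Part
3 of Lemma \ref{first}, the divisor of $b_2$ off $Z$ depends on at most one
parameter.

To bound the numbers $r_i$, consider the residue of $d$ at $z_i$. It is
semisimple and preserves the fiber of $\cF_l$ whenever $b_l$ vanishes at $z_i$.
Each of the resulting diagonal blocks has a cyclic vector, and therefore has
distinct eigenvalues. The sizes of the blocks are $(5)$, $(2,3)$, $(4,1)$ or
$(2,2,1)$, according as neither of $b_2,b_4$ vanishes, only $b_2$ does, only
$b_4$ does, or both do. In these cases $r_i$ is at most $0$, $2$, $1$ and $4$
respectively.

Suppose first that $b_4$ has no zero off $Z$. Then we may take $p=1$, while
$\sum r_i\le2n+2\eta\le4$ by (\ref{n}). Suppose next that $b_4$ has a zero off
$Z$. Then $\eta=1$ and we may take $p=2$, while $\sum r_i\le2n\le2$. In bothcases $6-\sum r_i>p$, which contradicts Lemma \ref{count}.

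Thus $12\tau\in S$. This proves Part 4 of Theorem \ref{main}. \qed

\end{document}
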